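# Galois groups of $abc$-polynomials and of the derivative of $1+X+\dots+X^n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every sufficiently large $n$, we prove that the Galois group of $1+2X+\dots+nX^{n-1}$ over $\mathbb Q$ is $A_{n-1}$ if $n$ or $n+1$ is twice an odd square, and $S_{n-1}$ otherwise. We also show that an $abc$-polynomial of large degree has alternating or symmetric Galois group, provided that $a$ is composite and its radical exceeds a fixed power of $\log a$.

## 1. Introduction

Let $a=b+c$, where $b>c\ge 1$ are coprime integers. The trinomial $g:=cX^a-aX^c+b$ has a double root at $1$, and the quotient
$$f:=\frac{cX^a-aX^c+b}{(X-1)^2}\in\mathbb Z[X]$$
is, up to reversing its coefficients, the *$abc$-polynomial* of Borisov [Bor]. We write $d:=a-2$ for its degree, $\Omega$ for its set of roots and $G\subseteq\operatorname{Sym}(\Omega)$ for its Galois group over $\mathbb Q$. The triple $(n+1,n,1)$ gives $f=X^{n-1}+2X^{n-2}+\dots+n$, whose reversal is the derivative of $1+X+\dots+X^n$.

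Filaseta conjectured that this derivative is always irreducible. Borisov, Filaseta, Lam and Trifonov [BFLT] proved it for all but $O(t^{1/3+\varepsilon})$ integers $n\le t$. Borisov [Bor] raised the same problem for all $abc$-polynomials, and solved it for a set of triples of density one. Irreducibility only says that $G$ is transitive, and the goal of this paper is to identify the group itself.

**Theorem 1.1.** *For every sufficiently large $n$, the Galois group of $1+2X+\dots+nX^{n-1}$ over $\mathbb Q$ is $A_{n-1}$ if $n$ or $n+1$ is twice an odd square, and $S_{n-1}$ otherwise.*

Galois groups of trinomials are usually found by means of a prime whose inertia group is generated by a transposition. Such primes need not exist here, because $f$ is separable modulo every prime not dividing $abc$. We use instead the wild ramification at the divisors of $abc$, together with the small height of the roots.

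Much of the argument applies to every triple. By a *block* we mean a subset $B\subseteq\Omega$ with at least two elements whose translates under $G$ are pairwise equal or disjoint. In particular, $\Omega$ is a block.

**Theorem 1.2.** *There are absolute constants $a_0$ and $\kappa$ such that the following holds whenever $a\ge a_0$.*

1. *The group $G$ is transitive. Every minimal block $B$ has at least $d/(\log a)^\kappa$ elements, and its stabiliser induces $\operatorname{Alt}(B)$ or $\operatorname{Sym}(B)$ on it.*
2. *If $a$ is composite and $\operatorname{rad}(a)>2(\log a)^\kappa$, then $G$ contains $A_d$.*

We bound the height of the roots in Section 2 and study their ramification in Section 3. The key ingredient is Corollary 3.3, which shows that the different at a prime $p$ accounts for almost the whole power of $p$ in $abc$, after a correction of negligible height. Section 4 combines this with a Lehmer-type bound of Delsinne and the classification of finite simple groups to prove Theorem 1.2. In Section 5 we treat the remaining values of $a$ when $c=1$, which yields Theorem 1.1.

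Two questions are left open. Our arguments are asymptotic, so they say nothing about small degrees. Moreover, if $c>1$ and $a$ is prime or has very small radical, we obtain only part (1) of Theorem 1.2. The relation of our proofs to earlier work is described in Remarks 3.5, 4.5 and 5.4.

## 2. Roots and their heights

### 2.1. Elementary properties

Throughout the paper $a$ is assumed to be large, and all estimates are uniform in $b$ and $c$. We denote by $h$ the absolute logarithmic Weil height, and by $\omega(N)$ the number of prime divisors of $N$.

Since $g'=acX^{c-1}(X^b-1)$ and $g''(1)=abc$, the polynomial $f$ is separable and $f(1)\ne0$. For each of the pairs
$$(N,r)\in\{(a,c),\ (b,-c),\ (c,a)\},$$
the integers $r$ and $N-r$ are coprime to $N$, and the Laurent polynomial
$$X^N-1-\frac Nr\,(X^r-1)\tag{2.1}$$
equals $g/c$, $g/(cX^c)$ and $-g/a$ respectively. Hence no $\alpha\in\Omega$ satisfies $\alpha^N=1$. The number
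$$\lambda(\alpha):=\frac{\alpha^a-1}{a}=\frac{\alpha^c-1}{c}$$
is therefore non-zero, and it determines $\alpha$ because $\gcd(a,c)=1$.

A complex root with $|\alpha|\le1$ satisfies $b\le(a+c)|\alpha|^c$, while one with $|\alpha|\ge1$ satisfies $c|\alpha|^a\le 2a|\alpha|^c$. This gives
$$-\frac2b\le\log|\alpha|\le\frac1b\log\frac{2a}{c}.\tag{2.2}$$

### 2.2. An upper bound for the height

**Lemma 2.1.** *Every $\alpha\in\Omega$ satisfies $h(\alpha)\le\left(\tfrac32+o(1)\right)\dfrac{\log a}{a}$.*

*Proof.* Put $\lambda:=\lambda(\alpha)$ and $u:=\lambda/(\alpha-1)$. We claim that $\log|u|_v=(a-1)\log^+|\alpha|_v$ at every finite place $v$. If $|\alpha|_v>1$, then $v$ divides $c$, so $|a|_v=1$ and the claim is clear. If $\alpha$ is $v$-integral, then so are $au$ and $cu$, hence so is $u$. Moreover, the congruences $\alpha^a\equiv\alpha^c\equiv1 \pmod\lambda$ imply $\alpha\equiv1\pmod\lambda$. Thus $u$ is a unit at $v$, as claimed.

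At an archimedean place we have $|\lambda|\ge a^{-3/2}$. Otherwise the number
$$c\log(1+a\lambda)-a\log(1+c\lambda)=-abc\int_0^\lambda\frac{t\,dt}{(1+at)(1+ct)}=-\frac{abc}{2}\lambda^2(1+o(1))$$
would be non-zero and of modulus less than $1$. But it lies in $2\pi i\mathbb Z$, because $(1+a\lambda)^c=(1+c\lambda)^a$. Since $|\alpha-1|\le3$, we get
$$\max(1,|\alpha|)^a\le1+a|\lambda|\le6a^{3/2}|u|.$$
The product formula for $u$ now gives $(a-1)h(\alpha)\le\log(6a^{3/2})$. ∎

## 3. Primes dividing $abc$: ramification and transitivity

The aim of this section is to describe the action of inertia on $\Omega$ and to deduce that $G$ is transitive.

For each prime $p$ we fix an embedding $\overline{\mathbb Q}\subseteq\overline{\mathbb Q}_p$. Let $v=v_p$ be the valuation with $v(p)=1$, and let $I\subseteq G$ be the inertia group. We write $\delta(\alpha)$ for the valuation of the different of $\mathbb Q_p^{\rm nr}(\alpha)/\mathbb Q_p^{\rm nr}$. The facts about differents that we use can be found in [Ser, Chapter III].

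By the Newton polygon of $g$, all roots are $v$-units, with two exceptions:

- if $p^e\,\|\,b$, exactly $c$ roots are non-units, and they have valuation $e/c$;
- if $p^e\,\|\,c$, exactly $b$ roots are non-units, and they have valuation $-e/b$.

Now let $N\in\{a,b,c\}$ and $p^e\,\|\,N$ with $e\ge1$. By (2.1), each unit root is of the form $\alpha=\zeta(1+t)$ with $\zeta^{N/p^e}=1$ and $v(t)>0$.

**Proposition 3.1.** *Every unit root $\alpha=\zeta(1+t)$ is of one of the following types.*

1. *$v(t)=1/p$ and $\delta(\alpha)\ge1$. If $p$ is odd, the $I$-orbit of $\alpha$ has $p$ elements.*
2. *$p$ is odd, $v(t)=1/(p-2)$ and $\delta(\alpha)=1-v(t)$. For each odd $p$, these roots form a single $I$-orbit $O_p$ with $p-2$ elements.*
3. *For some $2\le s\le e$ we have $v(t)=1/(p^s-p^{s-1})$ and $\delta(\alpha)\ge s-1/(p-1)$, and the $I$-orbit of $\alpha$ has $p^s-p^{s-1}$ elements.*

*Proof.* Substituting $X=\zeta(1+T)$ in (2.1) gives a power series $\Phi=\sum\phi_iT^i$ with integral coefficients in $\mathbb Q_p^{\rm nr}$, namely
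$$\phi_0=\frac Nr(1-\zeta^r),\qquad \phi_i=\binom Ni-\frac Nr\zeta^r\binom ri\quad(i\ge1).$$
For $i\ge1$ we have $v(\phi_i)\ge e-v(i)$, with equality when $i=p,p^2,\dots,p^e$. If $\zeta\ne1$, then $v(\phi_0)=e$. If $\zeta=1$, then $\phi_0=\phi_1=0$ and $\phi_2=N(N-r)/2$.

Hence the Newton polygon of $\Phi$ passes through the points $(p^s,e-s)$ for $1\le s\le e$. It starts at $(0,e)$ if $\zeta\ne1$, and at $(2,e-v(2))$ if $\zeta=1$. This gives the stated values of $v(t)$; when $p=2$, we assign all roots with $v(t)=1/2$ to type (1).

Apart from these roots at $p=2$, each side of the polygon has height one. Its zeros therefore form a single $I$-orbit, and $t$ is a uniformiser of $\mathbb Q_p^{\rm nr}(\alpha)$. This extension is wildly ramified in type (1) and tame of degree $p-2$ in type (2), which proves the assertions on $\delta(\alpha)$ in those cases.

In type (3), $\delta(\alpha)$ is the sum of $v(t-t')$ over the other zeros $t'$ on the same side. The derivative $\Phi'(t)=N(\alpha^N-\alpha^r)/(1+t)$ has valuation at least $e$. By Weierstrass preparation, so does the product of $t-t'$ over all other zeros in the open unit disc, counted with multiplicity. The $p^{s-1}$ zeros of larger valuation contribute $1/(p-1)$ in total, and each of the $e-s$ later sides contributes $1$. Therefore $\delta(\alpha)\ge s-1/(p-1)$. ∎

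A root may thus have different much smaller than $e$. The next result shows that such a root is correspondingly close to a root of unity of lower order.

**Proposition 3.2.** *For every unit root $\alpha$ and every integer $1\le J\le e$,*
$$\delta(\alpha)+v\big(\alpha^{N/p^J}-1\big)\ge e+1-J.$$

*Proof.* The second term equals $\nu:=v\big((1+t)^{p^{e-J}}-1\big)$. We repeatedly use
$$v((1+x)^p-1)\ge\min(p\,v(x),\,1+v(x)).$$
In type (1) this gives $\nu\ge e-J$, and in type (2) it gives $\nu\ge v(t)+e-J$. In type (3) with $s\le e-J+1$, it gives $\nu\ge 1/(p-1)+e-J-(s-1)$. In type (3) with $s\ge e-J+2$, we already have $\delta(\alpha)\ge s-1\ge e+1-J$. In each case Proposition 3.1 completes the proof. ∎

**Corollary 3.3.** *There exist a polynomial $\Psi\in\mathbb Z[X]$ and, for each $N\in\{a,b,c\}$, a divisor $\widetilde N$ of $N$ with $N/\widetilde N\le a^{o(1)}$, such that:*

1. *$\Psi$ is a product of $w=o(\log a)$ binomials $X^q-1$ with $1\le q<a$;*
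2. *every $\alpha\in\Omega$ satisfies $\Psi(\alpha)\ne0$ and $h(\Psi(\alpha))=o(\log a)$, and $|\Psi(\alpha)|\le a^{o(1)}$ in every complex embedding;*
3. *$\delta(\alpha)+v_p(\Psi(\alpha))\ge v_p(\widetilde N)$ for every prime $p\mid N$ and every $v_p$-unit root $\alpha$.*

*Proof.* Put $Y:=\log a/\log\log a$, and let $J_p$ be the least positive integer with $p^{J_p}\ge Y$. Define
$$\Psi:=\prod_N\prod_p\big(X^{N/p^{J_p}}-1\big),\qquad \widetilde N:=\prod_p p^{\,e+1-J_p},$$
where $p$ runs over the primes with $p^e\,\|\,N$ and $e\ge J_p$. Then (3) follows from Proposition 3.2. Moreover $N/\widetilde N\le Y^{\pi(Y)}=a^{o(1)}$ and $w\le\omega(abc)=o(\log a)$. By Mertens' theorem,
$$\frac{\deg\Psi}{a}\le\sum_{p\mid abc}p^{-J_p}\le\frac{\pi(Y)}{Y}+\sum_{Y\le p\le\log a}\frac1p+\frac{\omega(abc)}{\log a}=o(1).$$
The bounds in (2) now follow from Lemma 2.1 and (2.2). Finally, $\Psi(\alpha)\neq0$ because $\alpha^N\ne1$. ∎

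**Proposition 3.4.** *The group $G$ is transitive.*

*Proof.* Suppose that $\Sigma\subseteq\Omega$ is an orbit with $m\le d/2$ elements. Consider the non-zero rational number $\Delta:=\prod(\alpha-\beta)$, where the product runs over the ordered pairs of distinct elements of $\Sigma$. Hadamard's inequality for the Vandermonde determinant and (2.2) give
$$\frac1m\log|\Delta|\le\log a+\frac mb\log\frac{2a}{c}.\tag{3.1}$$

We now bound $\log|\Delta|=\sum_p v_p(\Delta)\log p$ from below. Let $x_p$ be the proportion of elements of $\Sigma$ which are not $v_p$-units, put $\ell_p:=v_p(abc)\log p$, and set
$$\xi:=\sum_{p\mid b}x_p\ell_p,\qquad \eta:=\sum_{p\mid c}x_p\ell_p.$$
For $\alpha\in\Sigma$, the number $\xi/c$ is the finite part of $h(1/\alpha)$. Hence Lemma 2.1 gives
$$z:=\frac{a\,\xi}{c\log a}\le\frac32+o(1).\tag{3.2}$$

If $\alpha\in\Sigma$ is a $v_p$-unit, the sum of $v_p(\alpha-\beta)$ over the other units $\beta\in\Sigma$ is at least $\delta(\alpha)$. By Corollary 3.3, the pairs of units therefore contribute at least
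$$\log(abc)-\xi-\eta-o(\log a)$$
to $\frac1m\log|\Delta|$. The remaining pairs contribute at least $x_p(mx_p-1)\ell_p/c\ge0$ for each $p\mid b$, and at least $-m(2x_p-x_p^2)\ell_p/b$ for each $p\mid c$. Comparing with (3.1), we obtain
$$\log(bc)-\xi-\eta+\frac1c\sum_{p\mid b}x_p(mx_p-1)\ell_p\le\frac mb\Big(\log\frac ac+\sum_{p\mid c}(2x_p-x_p^2)\ell_p\Big)+o(\log a).\tag{3.3}$$

Suppose first that $c\le a/5$. Since $\eta\le\log c$, (3.2) shows that the left side of (3.3) is at least $(7/10-o(1))\log a$. The right side is at most $(5/8+o(1))\log a$, which is a contradiction.

Suppose now that $c>a/5$, so that $\log b$ and $\log c$ both equal $\log a+O(1)$. The product formula and (2.2) give $\xi/c-\eta/b=O(1/a)$, so $\eta=(zb/a)\log a+O(1)$. By the Cauchy–Schwarz inequality,
$$\sum_{p\mid b}x_p^2\ell_p\ge\frac{\xi^2}{\log a},\qquad \sum_{p\mid c}x_p^2\ell_p\ge\frac{\eta^2}{\log a}.$$
Put $\theta:=m/a\le1/2$. Dividing (3.3) by $\log a$, we find
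$$2-z+\theta z^2\,\frac ca\le\theta\Big(2z-z^2\,\frac ba\Big)+o(1),$$
that is, $(2-z)(1-\theta z)\le o(1)$. By (3.2) this product is at least $1/8-o(1)$, again a contradiction. ∎

**Remark 3.5.** The $p$-adic location of the roots is also the starting point of [Bor] and [BFLT]. The role of $\Psi$ is to let us use almost all of $abc$, rather than only its radical.

## 4. Blocks and alternating groups

In this section we show that small height forces $G$ to be close to the full symmetric group, and we prove Theorem 1.2.

### 4.1. Fields generated by several roots

We use the following relative form of the theorem of Amoroso and David [AD].

**Theorem 4.1** (see [Del, Théorème 1.6]). *For every $s\ge1$ there are positive constants $C_s$ and $k_s$ with the following property. If $\gamma_1,\dots,\gamma_s$ are multiplicatively independent algebraic numbers generating an extension of degree at most $D$ of $\mathbb Q^{\rm ab}$, then*
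$$h(\gamma_1)\cdots h(\gamma_s)\ge\frac{1}{C_s\,D\,(\log 3D)^{k_s}}.$$

**Proposition 4.2.** *Fix $s\ge1$. If $a$ is large in terms of $s$, any $s$ distinct roots $\alpha_1,\dots,\alpha_s$ of $f$ are multiplicatively independent, and*
$$[\mathbb Q^{\rm ab}(\alpha_1,\dots,\alpha_s):\mathbb Q^{\rm ab}]\ge a^s(\log a)^{-O_s(1)}.\tag{4.1}$$

*Proof.* Independence implies (4.1), by Theorem 4.1 and Lemma 2.1. We prove independence by induction on $s$. By Proposition 3.4 all roots have the same height $h_0$. It is positive, because some root is a non-unit at a prime dividing $b$. This settles the case $s=1$.

Let $s\ge2$, and suppose that $\alpha_1^{m_1}\cdots\alpha_s^{m_s}$ is a root of unity, with the $m_i$ not all zero. By induction, every such relation has all its exponents non-zero. We claim that there is one with $|m_i|\le M=(\log a)^{O_s(1)}$.

For $s=2$, comparing heights gives $|m_1|=|m_2|$, so we can take $M=1$. For $s\ge3$, the case $s=2$ shows that no quotient of two distinct roots is a root of unity. Hence $\alpha_s$ is its only conjugate over $F:=\mathbb Q^{\rm ab}(\alpha_1,\dots,\alpha_{s-1})$, and so $\alpha_s\in F$.

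Let $\Gamma$ be the group generated by the $\alpha_i$ modulo torsion, which is free of rank $s-1$. Each non-trivial $\gamma\in\Gamma$ forms an independent family with $s-2$ of the $\alpha_i$. As $[F:\mathbb Q^{\rm ab}]\le a^{s-1}$, Theorem 4.1 gives $h(\gamma)\ge h_0/R$ with $R=(\log a)^{O_s(1)}$. Consequently, the elements of $\Gamma$ of height at most $sMh_0$ are distinct modulo $q$-th powers whenever $q>2sMR$. There are thus at most $(2sMR+1)^{s-1}$ of them. This is less than $(M+1)^s$ for a suitable integer $M=(\log a)^{O_s(1)}$, and the claim follows from the pigeonhole principle.

Now put $\gamma_0:=\alpha_1^{m_1}\alpha_2^{m_2}$, which lies in $F':=\mathbb Q^{\rm ab}(\alpha_3,\dots,\alpha_s)$. Applying $\lambda$ to the $F'$-conjugates of $(\alpha_1,\alpha_2)$ produces distinct solutions of
$$(1+a\lambda_1)^{m_1}(1+a\lambda_2)^{m_2}=\gamma_0^{\,a},\qquad(1+c\lambda_1)^{m_1}(1+c\lambda_2)^{m_2}=\gamma_0^{\,c}.$$
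At each of them, the Jacobian determinant is a non-zero multiple of
$$(1+a\lambda_2)(1+c\lambda_1)-(1+a\lambda_1)(1+c\lambda_2)=b(\lambda_2-\lambda_1)\ne0.$$
These solutions are therefore isolated, and Bézout's theorem bounds their number by $4M^2$. Hence $\alpha_1,\dots,\alpha_s$ generate an extension of $\mathbb Q^{\rm ab}$ of degree at most $4M^2a^{s-2}$. This contradicts (4.1) for $s-1$. ∎

### 4.2. Primitive groups

The next lemma is our only use of the classification of finite simple groups.

**Lemma 4.3.** *There is an absolute integer $C$ such that every primitive permutation group of degree $m\ge2$ has a non-trivial conjugacy class with at most $m^C$ elements.*

*Proof.* Take a minimal normal subgroup. If it is abelian, it is regular and has $m$ elements, so we are done. Otherwise it is a power $T^j$ of a non-abelian simple group $T$, and $j\le m$ because $|T|^j$ divides $m!$. It then suffices to find a non-trivial $\operatorname{Aut}(T)$-orbit in $T$ of size $m^{O(1)}$. For this purpose we may discard finitely many groups $T$.

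If $T$ is alternating, we take the $3$-cycles. If $T$ is of Lie type of rank $\ell$ over $\mathbb F_q$, the embedding $T\subseteq S_m$ implies $q^\ell\le m^{O(1)}$, by [KL, §§5.2–5.3]. For bounded rank this gives $|T|\le m^{O(1)}$. In the remaining cases $T$ is classical, with natural module of dimension $\nu\ge9$. The matrices $x$ with $1\le\operatorname{rank}(x-1)\le2$ in the corresponding quasisimple group then give a non-empty set of at most $q^{8\nu}$ non-trivial elements of $T$. This set is stable under $\operatorname{Aut}(T)$, by the description of automorphisms in [KL, §2.1]. ∎

**Lemma 4.4.** *Suppose that $\Omega$ is partitioned into $k$ translates of a block of size $m>k$. If $a$ is composite, then $k\equiv1\pmod p$ for every odd prime $p\mid a$.*

*Proof.* All roots are $v_p$-units. By Proposition 3.1, every $I$-orbit other than $O_p$ has size divisible by $p$ and coprime to $p-2=|O_p|$. Let $B$ be one of the $k$ blocks which meets $O_p$. The number of $I$-translates of $B$ divides the size of every $I$-orbit meeting $B$.

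If $B\not\subseteq O_p$, this number is $1$. Then $B$ is a union of $I$-orbits which includes $O_p$, so $m\equiv-2\equiv km\pmod p$ and $k\equiv1\pmod p$.

If $B\subseteq O_p$, then $k<m<p$ and $O_p$ is a union of blocks. The complement of $O_p$ has $a-p>0$ elements, so $a-p=k'm$ for some $0<k'<p$. This is impossible, because $p$ divides $a-p$. ∎

*Proof of Theorem 1.2.* Transitivity is Proposition 3.4. Let $B$ be a minimal block, and put $m:=|B|$ and $k:=d/m$. Two distinct elements of $B$ generate a field of degree at most $dm$. Hence (4.1) with $s=2$ gives
$$k\le(\log a)^\kappa\tag{4.2}$$
for an absolute constant $\kappa$.

The group $H$ induced on $B$ by its stabiliser is primitive. Let $\sigma\in H$ lie in a conjugacy class given by Lemma 4.3, and put $s:=C+1$. If $\sigma$ moves at least $3s$ points, we can choose $\alpha_1,\dots,\alpha_s\in B$ such that the tuple
$$(\alpha_1,\sigma\alpha_1,\dots,\alpha_s,\sigma\alpha_s)$$
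has distinct entries. An $H$-translate of this tuple is determined by a conjugate of $\sigma$ and $s$ points of $B$. Its $G$-orbit therefore has at most $km^{C+s}\le a^{2s-1}$ elements, which contradicts (4.1) for $2s$.

Thus $\sigma$ moves fewer than $3s$ points. By a theorem of Jordan (see [DM, Theorems 5.3A and 5.4A]), the minimal degree of a primitive group not containing the alternating group tends to infinity with the degree. Hence $H\supseteq\operatorname{Alt}(B)$, which proves (1).

If $a$ is composite and $k>1$, Lemma 4.4 gives $\operatorname{rad}(a)\le2k$. Under the hypotheses of (2) we must therefore have $k=1$, so that $G=H$. ∎

**Remark 4.5.** Combining a Lehmer-type bound with Bézout's theorem to exclude multiplicative relations is an idea of Bombieri, Masser and Zannier [BMZ]. The principle that small height produces large alternating groups on blocks of conjugates appears in work of Jha and Thangadurai [JT, §1.8], who build on work of Chen. We do not use their results.

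## 5. The derivative of $1+X+\dots+X^n$

In this section $(a,b,c)=(n+1,n,1)$, so all roots of $f$ are algebraic integers. We want to prove that $G$ is primitive. Suppose therefore that $\Omega$ is partitioned into $k>1$ translates of a minimal block of size $m$, and recall that $k$ satisfies (4.2). For each of these translates $B$ and each $j\ge1$, put
$$\tau_j(B):=\sum_{\alpha\in B}\alpha^j\,\Psi(\alpha).$$
For fixed $j$, these $k$ algebraic integers are permuted transitively by $G$. We will show that they are too small to have the divisibility which ramification imposes on them.

**Lemma 5.1.** *There is a divisor $b^*\ge a^{1-o(1)}$ of $b$ which divides every $\tau_j(B)$. If $a$ is composite, the same holds for a divisor $a^*\ge a^{1-o(1)}$ of $a$.*

*Proof.* Let $p\mid b$ be odd. There is a unique root which is not a $v_p$-unit, and its block is stable under $I$. By Proposition 3.1, this block has size $m\equiv\pm1\pmod p$. Since $km=b-1$, we get $k\equiv\pm1\pmod p$. Hence $\operatorname{rad}(b)\le2k^2$. If $a$ is composite, then also $\operatorname{rad}(a)\le2k$ by Lemma 4.4.

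Now take $N\in\{a,b\}$ with $\operatorname{rad}(N)\le2k^2$, a prime $p\mid N$, and one of the blocks $B$. The stabiliser of $B$ in $I$ defines an extension $K/\mathbb Q_p^{\rm nr}$ of degree at most $k$. Its different has valuation at most $1+\log k/\log p$. The number $\tau_j(B)$ is a sum of traces $\operatorname{Tr}_{K(\alpha)/K}(\alpha^j\Psi(\alpha))$.

The trace maps the inverse different into the integers of $K$. For a unit root $\alpha$, transitivity of the different and Corollary 3.3 therefore give
$$v\big(\operatorname{Tr}_{K(\alpha)/K}(\alpha^j\Psi(\alpha))\big)\ge v(\Psi(\alpha))+\delta(\alpha)-2-\frac{\log k}{\log p}\ge v(\widetilde N)-2-\frac{\log k}{\log p}.$$
A non-unit root has valuation $v(N)$, so its contribution satisfies the same lower bound. As $B$ is arbitrary, the resulting bound for $\tau_j(B)$ holds at every place above $p$.

Thus all the $\tau_j(B)$ are divisible by a divisor of $N$ which is at least $\widetilde N/(\operatorname{rad}(N)^3k^{\omega(N)})$. This is $a^{1-o(1)}$, because both $\log k$ and $\omega(N)$ are $O(\log\log a)$. ∎

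When $a$ is prime, we compensate for the missing divisor $a^*$ by the following two lemmas.

**Lemma 5.2.** *For every $B$ and every integer $1\le L\le a$,*
$$\sum_{j=1}^{L}|\tau_j(B)|^2\le m\,a^{1+2L/b+o(1)}.$$

*Proof.* We first show that distinct roots satisfy $|\alpha-\beta|\gg1/a$. Suppose that $|\alpha-\beta|\le\varepsilon/a$ for a small absolute constant $\varepsilon$. The identity $(\alpha^a-\beta^a)/(\alpha-\beta)=a$ then gives $\alpha^b=1+O(\varepsilon)$. Since $\alpha^b-1=b(1-1/\alpha)$, we get $\alpha=1+O(\varepsilon/a)$. Hence $\alpha^i$ has positive real part for $0\le i\le d$. This contradicts $f(\alpha)=0$, because $f$ has positive coefficients.

By (2.2), each sector of angle $1/a$ therefore contains $O(\log a)$ roots. Since $|1-\alpha\bar\beta|$ is at least a constant times the angle between $\alpha$ and $\beta$, we obtain
$$\sum_{\beta\in\Omega}\min\Big(L,\frac2{|1-\alpha\bar\beta|}\Big)\ll a(\log a)^2$$
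for each $\alpha\in\Omega$. Moreover, (2.2) gives
$$\Big|\sum_{j=1}^L(\alpha\bar\beta)^j\Big|\ll a^{2L/b}\min\Big(L,\frac2{|1-\alpha\bar\beta|}\Big).$$
The lemma follows on expanding the squares and using $|\Psi(\alpha)|\le a^{o(1)}$. ∎

**Lemma 5.3.** *If $a$ is prime, then $\tau_j(B)=0$ for at most $m$ integers $1\le j<a$.*

*Proof.* By Proposition 3.1, every root $\alpha$ generates the extension $\mathbb Q_a^{\rm nr}(\pi)$ with $\pi^d=a$, and $\alpha-1$ is a uniformiser of it. The cyclic group $I$ acts regularly on $\Omega$. Hence $B$ is the orbit of any $\alpha\in B$ under the automorphisms $\pi\mapsto\zeta\pi$ with $\zeta^m=1$. Write
$$\alpha^j\Psi(\alpha)=\sum_{i=0}^{d-1}c_i(j)\,\pi^i$$
with integral coefficients in $\mathbb Q_a^{\rm nr}$. Then $\tau_j(B)=m\sum_{m\mid i}c_i(j)\pi^i$. Since $m<d$, the vanishing of $\tau_j(B)$ implies $c_m(j)=0$.

By Corollary 3.3(1), $\Psi(\alpha)$ is a unit multiple of $\pi^w$, with $w\le m$. Expanding $\alpha^j=\sum_i\binom ji(\alpha-1)^i$, we see that the reduction of $c_m(j)$ modulo $a$ is a polynomial in $j$ over $\overline{\mathbb F}_a$ of degree exactly $m-w$. It has at most $m$ zeros. ∎

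*Proof of Theorem 1.1.* We derive a contradiction from the assumption $k>1$.

Suppose first that $a$ is composite. For $1\le j\le m$, (2.2) shows that all conjugates of $\tau_j(B)$ have modulus at most $a^{3/2+o(1)}$. By Lemma 5.1, $\tau_j(B)$ is divisible by $a^*b^*\ge a^{2-o(1)}$. Hence $\tau_1(B)=\dots=\tau_m(B)=0$. The matrix $(\alpha^j)$, with $\alpha\in B$ and $1\le j\le m$, is invertible. So $\Psi$ vanishes on $B$, contrary to Corollary 3.3.

Suppose now that $a$ is prime. Then $d$ is odd, so $k\ge3$. Put $L:=\lceil5m/4\rceil$, so that $L/b\le5/12+o(1)$. By Lemma 5.3, the numbers $\tau_j(B)$ are non-zero for at least $m/4$ values $j\le L$. For each such $j$, their product over the $k$ blocks is a non-zero rational integer divisible by $(b^*)^k$. The inequality of arithmetic and geometric means, followed by Lemma 5.2, gives
$$\frac m4\,(b^*)^2\le\frac1k\sum_B\sum_{j=1}^L|\tau_j(B)|^2\le m\,a^{11/6+o(1)}.$$
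This contradicts $b^*\ge a^{1-o(1)}$.

Thus $\Omega$ is a minimal block, and $G\supseteq A_{n-1}$ by Theorem 1.2(1). It remains to compute the discriminant. Every root satisfies $f'(\alpha)=n(n+1)/(\alpha(\alpha-1))$, while $f(0)=n$ and $f(1)=n(n+1)/2$. Therefore
$$\operatorname{disc}(f)=(-1)^{(n-1)(n-2)/2}\cdot2\,n^{\,n-3}(n+1)^{\,n-2}.$$
This is a square exactly when $n\equiv1\pmod4$ and $2(n+1)$ is a square, or $n\equiv2\pmod 4$ and $2n$ is a square. These are the cases in which $n+1$ or $n$ is twice an odd square. ∎

**Remark 5.4.** Power sums over the roots of a hypothetical factor, estimated at the finite and infinite places, are used in [BFLT]. The sums $\tau_j(B)$ are a weighted version of these over the field of definition of a block. Lemma 5.3 is modelled on the proofs, by reduction modulo $p$, of Chebotarëv's theorem on the minors of the Fourier matrix of prime order $p$ (see [Tao]).
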